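\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[twoside]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Pontryagin Maximum Principle -- the limits of its refinements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that the Pontryagin maximum principle cannot be refined to an effective necessary and sufficient test. Local optimality of an extremal of a polynomial optimal control problem, and small-time local controllability of a polynomial system, are undecidable: they are $\Sigma^0_2$-complete and $\Pi^0_2$-complete, respectively. The same construction gives an explicit polynomial system on $\R^5$ which is small-time locally controllable, but which no continuous time-periodic feedback, static or dynamic, can stabilize. This answers a question of Coron in the negative. The obstruction is an integer-valued homotopy invariant of small closed trajectories.
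\end{abstract}

{\small\textbf{Key words:} optimal control, high-order maximum principle, local controllability, time-varying feedback, homotopy, undecidability\\}

{\small\textbf{MSC 2020:} 49K15, 93B05, 93D15 (Primary); 03D35 (Secondary)}

\section{Introduction}\label{sec:intro}

\subsection{Refinements of the maximum principle}
The classical proof of the Pontryagin maximum principle (PMP) \cite{pontryagin} is an argument about controllability. The cost is added to the system as a new variable, and a continuous family of variations of the control is built. If these variations move the end-point in all directions, a fixed point theorem produces a cheaper trajectory with the same boundary data. Grabowski and J\'o\'zwikowski \cite{GJ} showed that this argument works on every almost Lie algebroid, with a homotopy class of paths in place of the end-points.

The PMP is only a necessary condition, and much of geometric control theory grew from the wish to sharpen it into a criterion. The basic case is that of a constant trajectory, where the task is to recognize \emph{small-time local controllability} (STLC). Many necessary conditions and many sufficient conditions are known for these two problems; see \cite{krener,sussmann,AG} and, for recent work, \cite{BM,AR,AM}. None of them is both necessary and sufficient in general. Sontag \cite{sontag} and Kawski \cite{kawski_np} proved NP-hardness results for controllability. To our knowledge, it has remained open whether STLC of a polynomial system can be decided at all (see \cite{agrachev,BT} for background).

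\subsection{Controllability and stabilization}
A related question is whether the steering controls of a controllable system can be chosen continuously. Brockett \cite{brockett} showed that an STLC system need not be stabilizable by a continuous feedback $u(q)$. One can then give up continuity \cite{CLSS}, or let the feedback depend periodically on time. Coron proved that the second method works for bracket-generating systems without drift \cite{coron92}. He also proved that it works for analytic systems of dimension at least four whose origin is \emph{locally continuously reachable in small time} \cite{coron95}.

The classical sufficient conditions for STLC give this stronger property. Coron asked whether every analytic STLC system has it, and so can be stabilized by a continuous periodic feedback; see \cite[Sect.~11.2]{coron_book}.

\subsection{Two negative answers}
For a polynomial $L(x,u)$ on $\R^m\times\R^m$ with $L(0,0)=0$, consider the optimal control problem (OCP)
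\begin{equation}\tag{P}\label{eqn:P}
\text{minimize } J(x)=\int_0^T L(x,\dot x)\,\dd t\ \text{ over Lipschitz curves with } x(0)=x(T)=0.
\end{equation}
Adding the cost as a variable gives a control system $\Sigma(L)$, and adding integrators gives a control-affine system $\Sigma'(L)$:
$$\Sigma(L):\quad \dot x=u,\ \ \dot w=L(x,u);\qquad\qquad
\Sigma'(L):\quad \dot x=v,\ \ \dot v=u,\ \ \dot w=L(x,v).$$
For $x=(y,s,z)\in\R\times\R\times\C=\R^4$ put
\begin{equation}\label{eqn:Lstar}
\begin{split}
L_*(x,\dot x)={}&y^2\,\big|\,y^8(y\dot z-6z\dot y)-iz(y\dot s-6s\dot y)\big|^2\\
&+4y^2\dot y^2\Big[(s^2-y^{12})^2+(s^2+y^{12})|z-y^6|^2\Big]+y^{48}-48\,y^{41}s\,\dot y .
\end{split}
\end{equation}

\begin{theorem}\label{thm:A}
The polynomial systems $\Sigma(L_*)$ on $\R^5$ and $\Sigma'(L_*)$ on $\R^9$ are STLC at the origin, and the extremal $x\equiv0$ of \eqref{eqn:P} is not locally optimal for any $T$. Nevertheless, the following hold:
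\begin{itemize}
\item there is no family $x_\beta$, $\beta\in[0,1]$, of competitors in \eqref{eqn:P}, with uniformly bounded velocities and continuous in the uniform topology, such that $x_0\equiv0$ and $J(x_\beta)<0$ for all $\beta>0$;
\item for neither system is the origin locally continuously reachable, in any time;
\item neither system can be locally asymptotically stabilized by a continuous time-periodic feedback, static or dynamic, of any period.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:B}
For polynomial data with integer coefficients:
\begin{itemize}
\item STLC at the origin is a $\Pi^0_2$-complete property. This remains true for control-affine systems of a certain fixed dimension and bounded degree;
\item local optimality of $x\equiv0$ in \eqref{eqn:P}, with $T=1$, is a $\Sigma^0_2$-complete property. This remains true for a class of problems in which $x\equiv0$ satisfies the PMP and $L$ is convex in $\dot x$.
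\end{itemize}
In particular, both properties are undecidable.
\end{theorem}

\subsection{Discussion of the results and the proof}
A $\Pi_2^0$-complete set is not recursively enumerable, and neither is its complement. Consider any effectively generated list, possibly infinite, of valid necessary conditions for local optimality or for STLC, each checkable by a finite computation. By Theorem \ref{thm:B}, some example passes all these tests without having the property. Likewise, every such list of sufficient conditions misses some example. Theorem \ref{thm:A} adds a geometric limitation: a non-optimal extremal need not admit any continuous variation that lowers the cost.

Both results come from one construction. We design a cost which can be negative only if the curve leaves the origin along one branch, crosses to a second branch along a helix, and returns. The helix meets the second branch only if it makes a whole number of turns, and this number grows as the curve shrinks. Several helices give several integers, on which a Diophantine equation can be imposed. With one helix, the number of turns gives a homotopy invariant. The main work is to prove these statements for all small closed curves, as a polynomial cost enforces the constraints only approximately.

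The closest earlier example is due to Kawski \cite{kawski_sw}, who found that STLC may require an unbounded number of switchings. Detecting integer zeros of a polynomial $D$ by the function $D^2+\sum\sin^2$ is an idea of Richardson \cite{richardson}. Perturbing a stable equation by a constant vector comes from Brockett's argument \cite{brockett}. The upper bound for STLC in Theorem \ref{thm:B} uses normal self-reachability, as in \cite{grasse}.

Our systems have several inputs, and we have not tried to minimize their dimension or degree. Theorem \ref{thm:A} makes no claim about non-periodic feedback.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes the definitions and states the classical results we use. In Section \ref{sec:feedback} we show that a stabilizing feedback produces a connected family of closed trajectories. The cost function is constructed in Section \ref{sec:ocp}. Its two main properties, Theorems \ref{thm:dich} and \ref{thm:index}, are stated in Section \ref{sec:main}, and Section \ref{sec:ex} contains examples. Sections \ref{sec:neg}--\ref{sec:proof} contain the proofs.

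\section{Control systems and decision problems}\label{sec:prelim}

\subsection{Controllability and stabilization}
Let $\dot q=f(q,u)$, with $q\in\R^n$ and $u\in\R^m$, be a polynomial system such that $f(0,0)=0$. Controls are bounded and measurable. We follow the terminology of \cite{coron_book}.

\begin{definition}
The system is \emph{STLC} (at the origin) if for every $\eps>0$ there is a neighborhood of $0$ in which any point can be steered to any other in time $\eps$ by a control with $|u|\leq\eps$.

The origin is \emph{locally continuously reachable in time $T$} if there is a continuous map $q\mapsto u_q\in L^1([0,T],\R^m)$, defined near $0$, such that $u_q$ steers $q$ to $0$ and $\|u_q\|_\infty\to0$ as $q\to0$.
\end{definition}

A \emph{continuous periodic feedback} is a pair of continuous maps $\kappa(t,q,\eta)$ and $\chi(t,q,\eta)$, periodic in $t$ with a common period and defined for $(q,\eta)$ near $0\in\R^n\times\R^p$. It is \emph{static} if $p=0$ and \emph{dynamic} otherwise. It \emph{stabilizes} the system if the origin is a locally asymptotically stable equilibrium of
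\begin{equation}\label{eqn:closed}
\dot q=f\big(q,\kappa(t,q,\eta)\big),\qquad \dot\eta=\chi(t,q,\eta).
\end{equation}
Solutions need not be unique, so Lyapunov stability and attraction are required of all of them.

We shall use two standard facts about a family of analytic vector fields on $\R^n$ \cite[Chs.~5 and 8]{AS}. If the set reachable from $0$ has an interior point, then the family is bracket generating at $0$ (Nagano). If the family is bracket generating at $0$, then for every $\delta>0$ it contains fields $f_1,\dots,f_n$ such that $t\mapsto e^{t_1f_1}\circ\dots\circ e^{t_nf_n}(0)$ has rank $n$ at some $t\in(0,\delta)^n$ (Krener).

\subsection{Loops}
A \emph{loop} is a Lipschitz curve $x:[0,T]\to\R^m$ with $x(0)=x(T)$. We also view it as a map on the circle $\R/T\Z$, and write $\oint$ for the integral over a period. A loop is \emph{based} if $x(0)=0$. We put $\|x\|=\max_t|x(t)|$ and $J(x)=\oint L(x,\dot x)\,\dd t$. The curve $x\equiv0$ is \emph{locally optimal} in \eqref{eqn:P} if $J(x)\geq0$ for all based loops on $[0,T]$ with $\|x\|$ small enough.

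\begin{remark}
The system $\Sigma(L)$ is invariant under translations of $w$, so it reduces to the Atiyah algebroid $\mathrm{T}\R^m\times\R$. Two based loops give the same algebroid homotopy class in the sense of \cite{GJ} exactly when they have the same cost. The invariant constructed below concerns deformations through small trajectories of the control system itself.
\end{remark}

\subsection{Decision problems}
A set $S\subset\N$ is $\Pi^0_2$ if $S=\{e:\forall i\ \exists j\ R(e,i,j)\}$ for a decidable relation $R$. It is \emph{$\Pi^0_2$-complete} if, in addition, every $\Pi^0_2$ set is the preimage of $S$ under a computable map. The complements of such sets are called $\Sigma^0_2$ and \emph{$\Sigma^0_2$-complete}. Polynomials with integer coefficients are coded by natural numbers in any standard way.

Let $W_e$, $e\in\N$, be the standard enumeration of recursively enumerable subsets of $\N$. The set $\{e: W_e\text{ is infinite}\}$ is $\Pi_2^0$-complete \cite[Ch.~IV]{soare}. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{matiyasevich}, there is a polynomial $Q(e,b,t)$ with integer coefficients, $t$ being a tuple of unknowns, such that for $e,b\in\N$
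\begin{equation}\label{eqn:mrdp}
b\in W_e\iff Q(e,b,t)=0\text{ has a solution $t$ in non-negative integers}.
\end{equation}
After replacing each unknown by a sum of four squares, we may assume that \eqref{eqn:mrdp} also holds with arbitrary integers $t$.

\section{Feedback and families of closed trajectories}\label{sec:feedback}

We use Browder's continuation theorem \cite{browder}. It says that if $B\subset\R^n$ is a closed ball and $\Phi:[0,\beta_1]\times B\to B$ is continuous, then $\{(\beta,q):\Phi(\beta,q)=q\}$ contains a compact connected set meeting both $\beta=0$ and $\beta=\beta_1$.

\begin{lemma}[continuation]\label{lem:cont}
Let $G(t,q)$ be continuous and periodic in $t$, and let $0$ be a locally asymptotically stable equilibrium of $\dot q=G(t,q)$. Fix a unit vector $\mathbf e$. Then there is $T>0$ with the following property. For every $r>0$ there is a connected set $\mathcal C\subset[0,\infty)\times C([0,T],\R^n)$ of pairs $(\beta,q)$ satisfying
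\begin{equation}\label{eqn:pert}
\dot q=G(t,q)+\beta\mathbf e,\qquad q(0)=q(T),
\end{equation}
and $\|q\|\leq r$. The set $\mathcal C$ contains $(0,0)$ and at least one other pair, and all the other pairs have $\beta>0$.
\end{lemma}

\begin{proof}
Let $T_0$ be the period. After multiplying $G$ by a cut-off function, we may assume that it is defined for all $q$ and has compact support in $q$. This is harmless, since it suffices to treat small $r$. Choose $\rho>0$ such that all solutions with $|q(0)|\leq\rho$ tend to $0$. Choose $\rho'>0$ such that all solutions with $|q(0)|\leq\rho'$ stay in $\{|q|<\rho/2\}$.

There is a positive multiple $T$ of $T_0$ such that $|q(0)|\leq\rho$ implies $|q(T)|<\rho/2$. Otherwise, for each $j$, some solution with $|q(0)|\leq\rho$ would satisfy $|q(iT_0)|>\rho'$ for all $i\leq j$. By the Arzel\`a--Ascoli theorem, a subsequence would converge to a solution which does not tend to $0$.

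The same compactness argument gives $\beta_0>0$ such that every $C^1$ curve with $|q(0)|\leq\rho$ and $|\dot q-G(t,q)|\leq2\beta_0$ satisfies $|q(T)|<\rho$.

A solution of \eqref{eqn:pert} with $\beta=0$ and $|q(0)|\leq\rho$ extends periodically and tends to $0$, so it vanishes. By compactness again, there is $\beta_1\in(0,\beta_0]$ such that all solutions of \eqref{eqn:pert} with $0\leq\beta\leq\beta_1$ and $|q(0)|\leq\rho$ have $\|q\|\leq r$.

Take smooth $G_j$ with $|G_j-G|\leq\beta_0/j$. For $\beta\in[0,\beta_1]$, the time-$T$ map of $G_j+\beta\mathbf e$ sends the ball $\{|q|\leq\rho\}$ into itself. Browder's theorem gives a compact connected set $\mathcal C_j$ of pairs $(\beta,q)$, with $q$ a closed solution starting in this ball, which meets $\beta=0$ and $\beta=\beta_1$. All $\mathcal C_j$ lie in one compact subset of $[0,\beta_1]\times C([0,T],\R^n)$, so a subsequence converges in the Hausdorff metric. The limit $\mathcal C$ is connected, meets $\beta=0$ and $\beta=\beta_1$, and consists of solutions of \eqref{eqn:pert} with $|q(0)|\leq\rho$.
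\end{proof}

\section{The optimal control problem of a polynomial}\label{sec:ocp}

\subsection{Coordinates and notation}
Fix integers $1\leq l\leq k$ and $d\geq0$, and a real polynomial $D(\lambda_1,\dots,\lambda_k)$ of degree at most $d$. The state is
$$x=(y,s,z)\in\R^k\times\R\times\C^l=\R^m,\qquad m=k+1+2l.$$
Put $\mu=(y_1\cdots y_k)^2$. Where $\mu\neq0$, we use the rescaled variables
$$\lambda_j=y_j^{-2}\quad(j\leq k),\qquad \sigma=s/\mu^3,\qquad \zeta_j=z_j/\mu^3\quad(j\leq l).$$
Thus $\mu=1/(\lambda_1\cdots\lambda_k)$. A dot denotes the derivative along $\dot x$, and a prime denotes the derivative with respect to $\lambda$.

\subsection{The cost function}
Define
\begin{align*}
\alpha_j&=\dot\zeta_j-i\lambda_j\zeta_j\dot\sigma, &
F&=(\sigma^2-1)^2+(1+\sigma^2)\sum_{j\leq l}|\zeta_j-1|^2,\\
g&=\mu^{8d+24}, &
P&=\sum_{j\leq l}|\alpha_j|^2+D(\lambda)^2\dot\sigma^2+F\,|\dot\lambda|^2 .
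\end{align*}

\begin{definition}
The \emph{cost function associated with $D$} is
\begin{equation}\label{eqn:LD}
L_D=\mu^{2d+16}P+g-\sigma\dot g .
\end{equation}
\end{definition}

The term $P$ is a penalty. It lets $\lambda$ move freely on the two \emph{branches} $\{\sigma=\pm1,\ \zeta_1=\dots=\zeta_l=1\}$, where $F=0$. It lets $\sigma$ move freely only where $D(\lambda)=0$, and then each $\zeta_j$ has to rotate with frequency $\lambda_j$. The term $-\sigma\dot g$ rewards leaving the origin along the branch $\sigma=1$ and returning along the other. The term $g$ will absorb any gain obtained by small violations of these rules.

\begin{lemma}\label{lem:poly}
The function $L_D$ extends to a polynomial in $(x,\dot x)$ which is convex in $\dot x$ and vanishes where $\mu=0$. Its coefficients are integer polynomials in the coefficients of $D$. The curve $x\equiv0$ satisfies the PMP for \eqref{eqn:P}.
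\end{lemma}

\begin{proof}
The functions $\mu\lambda_j$, $\mu^3\zeta_j$, $\mu^dD(\lambda)$ and $\mu^{12}F$ are polynomials. So are
$$\mu^4\dot\sigma=\mu\dot s-3s\dot\mu,\qquad \mu^4\dot\zeta_j=\mu\dot z_j-3z_j\dot\mu,\qquad \mu^2\dot\lambda_j=-2\mu^2y_j^{-3}\dot y_j,$$
and these three vanish where $\mu=0$. Hence $\mu^8\alpha_j$, $\mu^{d+4}D\dot\sigma$ and $\mu^{16}F|\dot\lambda|^2$ are polynomials vanishing there. The same holds for $g$ and for $\sigma\dot g=(8d+24)s\mu^{8d+20}\dot\mu$. The claims about convexity and the coefficients are now clear.

Finally, $L_D(0,u)=0$ for all $u$, and $\pa_xL_D(0,0)=0$. So the PMP holds for the Hamiltonian $\langle\xi,u\rangle-L_D(x,u)$ with the covector $\xi\equiv0$.
\end{proof}

\section{The main theorems}\label{sec:main}

Let $\Lambda=(\pi\Z)^l\times\R^{k-l}$. We consider two mutually exclusive conditions on $D$:
\begin{description}
\item[(Z)] $D$ has zeros $\nu\in\Lambda$ with $\min_j\nu_j$ arbitrarily large;
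\item[(NZ)] there is $\delta>0$ such that $|D(\nu)|\geq\delta$ for all $\nu\in\Lambda$ with $\min_j\nu_j\geq1/\delta$.
\end{description}

\begin{theorem}\label{thm:dich}
Let $L=L_D$.
\begin{itemize}
\item[(a)] Assume {\rm(Z)}. For all $T,\eps>0$ there is a smooth based loop on $[0,T]$, vanishing near $0$ and $T$, with $|x|,|\dot x|,|\ddot x|\leq\eps$ and $J(x)<0$. Both $\Sigma(L)$ and $\Sigma'(L)$ are STLC.
\item[(b)] Assume {\rm(NZ)}. There is $r>0$ such that $J(x)\geq0$ for every loop with $\|x\|\leq r$, whatever its duration and speed. Neither $\Sigma(L)$ nor $\Sigma'(L)$ is STLC.
\end{itemize}
\end{theorem}

The second result concerns the cost \eqref{eqn:Lstar}. Let $\mathcal L(T,M,r)$ be the space of loops $x:[0,T]\to\R^4$ with $|\dot x|\leq M$ and $\|x\|\leq r$, equipped with the uniform topology. The loops need not be based. Let $\mathcal N(T,M,r)$ be the subset on which $J<0$.

\begin{theorem}\label{thm:index}
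Let $L=L_*$. For all $T,M>0$ there are $r>0$ and a locally constant function $\ind:\mathcal N(T,M,r)\to\{1,2,\dots\}$ such that
\begin{equation}\label{eqn:ind}
\pi\big(\ind(x)+1\big)\geq\|x\|^{-2}.
\end{equation}
Consequently, $\{0\}$ is the only connected subset of $\mathcal N(T,M,r)\cup\{0\}$ which contains the zero loop.
\end{theorem}

\section{Examples}\label{sec:ex}

\subsection{One helix}\label{ssec:one}
Take $k=l=1$, $d=0$ and $D=0$. Then $\mu=y^2$, $\sigma=s/y^6$ and $\zeta=z/y^6$, and substitution in \eqref{eqn:LD} gives $L_D=L_*$. Condition (Z) holds trivially.

\subsection{STLC is not semialgebraic}
Take $k=l=2$, $d=1$ and $D=\lambda_1-\lambda_2-a$, with $a\in\R$. Condition (Z) holds if $a\in\pi\Z$, and (NZ) holds otherwise. We obtain a family of systems, polynomial in $a$, which are STLC exactly for $a\in\pi\Z$. So STLC cannot be described by finitely many polynomial equations and inequalities in the coefficients, even for fixed dimension and bounded degree.

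\subsection{Diophantine equations}\label{ssec:dioph}
Let $Q$ be as in \eqref{eqn:mrdp}, and let $d_0$ be its degree. Choose $l$ so that $t$ has $l-2$ entries, and put $k=l+1$. Let $\widetilde Q(e,\tau,b,t)=\tau^{d_0}Q(e,b/\tau,t/\tau)$, and define
$$D_e(\lambda)=\widetilde Q\big(e,\lambda_2-\lambda_1,\lambda_1,\lambda_3-\lambda_1,\dots,\lambda_l-\lambda_1\big)^2
+\Big((\lambda_2-\lambda_1-3)^2+(\lambda_k-\lambda_1)^2-1\Big)^2 .$$
This polynomial has integer coefficients and degree at most $d=\max(2d_0,4)$.

\begin{lemma}\label{lem:dioph}
If $W_e$ is infinite, then $D_e$ satisfies {\rm(Z)}. If $W_e$ is finite, then $D_e$ satisfies {\rm(NZ)}.
\end{lemma}

\begin{proof}
Let $b\in W_e$, and let $Q(e,b,t)=0$ with integers $t_i\geq0$. Then $D_e$ vanishes at
$$\nu=\Big(\pi b,\ \pi(b+1),\ \pi(b+t_1),\dots,\pi(b+t_{l-2}),\ \pi b+\sqrt{1-(\pi-3)^2}\,\Big)\in\Lambda,$$
and $\min_j\nu_j=\pi b$. This proves the first claim.

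Now let $\nu\in\Lambda$ with $\nu_1/\pi\in\N\setminus W_e$. If $\nu_2-\nu_1\neq\pi$, then $|\nu_2-\nu_1-3|\geq3$, so $D_e(\nu)\geq64$. If $\nu_2-\nu_1=\pi$, the value of $\widetilde Q$ is $\pi^{d_0}$ times a non-zero integer, so $D_e(\nu)\geq1$. This proves the second claim.
\end{proof}

\section{Loops of negative cost}\label{sec:neg}

For the rest of the paper, fix a smooth non-decreasing function $\theta:\R\to[0,1]$ which equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$.

\begin{proof}[Proof of Theorem \ref{thm:dich}(a)]
Resting at the origin costs nothing, so we may assume that $T\leq1$. Let $\nu\in\Lambda$ be a zero of $D$ with all $\nu_j\geq1$. Put $y^*_j=\nu_j^{-1/2}$, and let $\mu_*$ and $g_*$ be the values of $\mu$ and $g$ at $y^*$. Concatenate three arcs of duration $T/3$. On each of them $\vartheta=\theta(3t/T)$, with $t$ measured from the start of the arc:
$$\begin{array}{llll}
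1. & y=\vartheta y^*, & \sigma=1, & \zeta_j=1;\\
2. & y=y^*, & \sigma=1-2\vartheta,\quad & \zeta_j=e^{i\nu_j(\sigma-1)};\\
3. & y=(1-\vartheta)y^*,\quad & \sigma=-1, & \zeta_j=1.
\end{array}$$
Here $s=\mu^3\sigma$ and $z_j=\mu^3\zeta_j$. Since $e^{-2i\nu_j}=1$ for $j\leq l$, the arcs form a smooth based loop $x$, which vanishes near $0$ and $T$. Since $\mu_*^3\nu_j^2\leq\mu_*$, its $C^2$ norm tends to $0$ as $\min_j\nu_j\to\infty$.

On the first and third arcs, $\alpha_j=\dot\sigma=F=0$. On the second, $\alpha_j=D=0$ and $\dot\lambda=0$. So $P=0$ throughout. Moreover, $0\leq g\leq g_*$ and $\oint\sigma\dot g\,\dd t=2g_*$. Hence
$$J(x)\leq Tg_*-2g_*<0,$$
while the same loop run backwards has cost at least $2g_*>0$.

To prove STLC, fix $\eps>0$ and take these two loops with duration $\eps/3$ and $|\dot x|,|\ddot x|\leq\eps$. Their convex combinations obey the same bounds, and the costs of these combinations fill a neighborhood of $0$ in $\R$.

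A small pair $(x_0,v_0)$ of position and velocity can be joined to $(0,0)$, in either direction and in time $\eps/3$, by a cubic arc. The $C^2$ norm and the cost of this arc tend to $0$ with $(x_0,v_0)$. To steer one small state of $\Sigma'(L)$ to another, follow such an arc to $(0,0)$, then a loop with the cost needed to adjust $w$, and then such an arc to the target. The same curves, with zero initial and final velocity, work for $\Sigma(L)$.
\end{proof}

\section{The basic estimates}\label{sec:est}

\subsection{Conventions}
In this section all curves lie in $\{|x|\leq\frac12\}$, so $4\leq\lambda_j\leq1/\mu$ wherever $\mu\neq0$. Integrals involving the rescaled variables are taken over the times at which $\mu\neq0$. The letter $C$ denotes constants which do not depend on the curve, its duration or its speed. By Lemma \ref{lem:poly} and the inequality between the arithmetic and geometric means,
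\begin{equation}\label{eqn:E}
J=E-\oint\sigma\dot g\,\dd t,\qquad\text{where}\quad
E:=\oint\big(\mu^{2d+16}P+g\big)\dd t\ \geq\ 2\oint\mu^{5d+20}\sqrt P\,\dd t .
\end{equation}

\subsection{Approximate primitives}
Put $\Psi_j=\zeta_je^{-i\lambda_j\sigma}$. This function is constant along the helices. Define two vectors in $\R^{l+1}$, with components numbered from $0$ to $l$:
$$h=\big(D(\lambda),\sin\lambda_1,\dots,\sin\lambda_l\big),\qquad
\varphi=\big(\sigma D(\lambda),-\Im\Psi_1,\dots,-\Im\Psi_l\big).$$

\begin{lemma}\label{lem:point}
We have
\begin{equation}\label{eqn:p1}
\max(1,|\sigma|)\,|\varphi-\sigma h|\leq C\mu^{-1}\sqrt F,\qquad
|\dot\varphi-\sigma\dot h|\leq C\mu^{-1}\sqrt P.
\end{equation}
If $c(\lambda)\in\R^{l+1}$ is smooth, $f=c\cdot h$ and $V=c\cdot\varphi$, then
\begin{equation}\label{eqn:p2}
|\dot V-\sigma\dot f|\leq C\mu^{-1}\big(|c|+|c'|\big)\sqrt P,
\end{equation}
with $C$ independent of $c$.
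\end{lemma}

\begin{proof}
The zeroth components of $\varphi-\sigma h$ and $\dot\varphi-\sigma\dot h$ are $0$ and $D\dot\sigma$, so they satisfy \eqref{eqn:p1}.

Let $1\leq j\leq l$, and choose $\sigma_0=\pm1$ with $\sigma_0\sigma\geq0$. Then
$$(1+|\sigma|)\,|\sigma-\sigma_0|=|\sigma^2-1|\leq\sqrt F,\qquad \max(1,|\sigma|)\,|\zeta_j-1|\leq\sqrt F.$$
Since $|\Psi_j-e^{-i\lambda_j\sigma_0}|\leq|\zeta_j-1|+\lambda_j|\sigma-\sigma_0|$, it follows that
\begin{equation}\label{eqn:p3}
\max(1,|\sigma|)\,\big|\Psi_j-(\cos\lambda_j-i\sigma_0\sin\lambda_j)\big|\leq2\lambda_j\sqrt F .
\end{equation}
The imaginary part gives $\max(1,|\sigma|)\,|\varphi_j-\sigma\sin\lambda_j|\leq3\lambda_j\sqrt F$, which is the first inequality in \eqref{eqn:p1}.

Next, $\dot\Psi_j=e^{-i\lambda_j\sigma}\alpha_j-i\sigma\dot\lambda_j\Psi_j$, and therefore
$$\dot\varphi_j-\sigma\dot h_j=-\Im\big(e^{-i\lambda_j\sigma}\alpha_j\big)+\sigma\dot\lambda_j\,(\Re\Psi_j-\cos\lambda_j).$$
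By \eqref{eqn:p3}, the modulus of this is at most $|\alpha_j|+2\lambda_j\sqrt F\,|\dot\lambda|\leq3\lambda_j\sqrt P$. This is the second inequality.

Finally, $\dot V-\sigma\dot f=\dot c\cdot(\varphi-\sigma h)+c\cdot(\dot\varphi-\sigma\dot h)$ and $|\dot c|\sqrt F\leq|c'|\sqrt P$. This gives \eqref{eqn:p2}.
\end{proof}

\begin{lemma}\label{lem:int}
Let $c(\lambda)\in\R^{l+1}$ be defined and smooth for $\min_j\lambda_j$ large, and let $f=c\cdot h$. Assume that $|c|+|c'|\leq C\mu^{5d+22}$. Then there is $r>0$ such that every loop with $\|x\|\leq r$ satisfies
$$\Big|\oint\sigma\dot f\,\dd t\Big|\leq\frac E4 .$$
\end{lemma}

\begin{proof}
Put $V=c\cdot\varphi$. Since $|\varphi|\leq C\mu^{-d-3}$, the function $V$ extends continuously by zero to $\{\mu=0\}$. By \eqref{eqn:p2},
\begin{equation}\label{eqn:p4}
|\dot V-\sigma\dot f|\leq C\mu^{5d+21}\sqrt P .
\end{equation}
Along a given loop, the right-hand side is bounded, because $\mu^{2d+16}P$ is a polynomial. The function $\sigma\dot f$ is bounded too, because $|\sigma|\leq\mu^{-3}$, $|f'|\leq C\mu^{4d+22}$ and $|\dot\lambda|\leq2\mu^{-3/2}|\dot x|$. Hence $\dot V$ is bounded on the set of times with $\mu\neq0$.

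This set is either the whole circle or a disjoint union of open arcs at whose ends $V=0$. In both cases $\oint\dot V\dd t=0$. Now $\mu\leq r^2$, so \eqref{eqn:p4} and \eqref{eqn:E} give $|\oint\sigma\dot f\,\dd t|\leq Cr^2E$.
\end{proof}

\subsection{Counting the turns}\label{ssec:turns}
Now let $L=L_*$, so that $\mu=1/\lambda$ and $g=\lambda^{-24}$. The zeroth components of $h$ and $\varphi$ vanish. We drop them and write $h=\sin\lambda$ and $\varphi=\varphi_1$. For $N=1,2,\dots$ put
$$I_N=[\pi N,\pi(N+1)),\qquad \theta_N(\lambda)=\pi\,\theta(\lambda/\pi-N).$$
The function $\theta_N$ rises from $0$ to $\pi$ in the middle third of $I_N$. It is constant near $y=0$, so $\sigma\,\dd\theta_N$ is a smooth one-form on $\R^4$. For a loop $x$ define
$$K_N=\oint\sigma\dot\theta_N\,\dd t,\qquad R_N=\int_{\{t\,:\,\lambda(t)\in I_N\}}\lambda\sqrt P\,\dd t .$$
The functional $K_N$ is continuous on $\mathcal L(T,M,r)$, since uniform convergence in this space implies weak-$*$ convergence of the velocities.

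\begin{lemma}\label{lem:quant}
For every loop, $\dist(K_N,2\pi\Z)\leq CR_N$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
The function $c=\sin\theta_N/\sin\lambda$ is smooth and supported in the middle third of $I_N$. It satisfies $|c|+|c'|\leq C$ uniformly in $N$. Put $V=c\varphi$ and $\Theta=\cos\theta_N+iV$. These are smooth functions on $\R^4$, and Lemma \ref{lem:point} gives
\begin{equation}\label{eqn:q1}
\max(1,|\sigma|)\,|V-\sigma\sin\theta_N|\leq C\lambda\sqrt F,\qquad
|\dot V-\sigma\dot\theta_N\cos\theta_N|\leq C\lambda\sqrt P .
\end{equation}
A direct computation shows that
$$\dot\Theta-i\sigma\dot\theta_N\Theta
=\dot\theta_N\Big[\sigma(V-\sigma\sin\theta_N)+(\sigma^2-1)\sin\theta_N\Big]
+i\Big[\dot V-\sigma\dot\theta_N\cos\theta_N\Big].$$
This vanishes unless $\lambda\in I_N$, and by \eqref{eqn:q1} its modulus is at most $C\lambda\sqrt P$. Multiply it by $\exp\big(-i\int_{t_0}^t\sigma\dot\theta_N\big)$ and integrate over one period starting at $t_0$. We obtain
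$$|\Theta(t_0)|\,\big|e^{-iK_N}-1\big|\leq CR_N\qquad\text{for every }t_0 .$$
If $|\Theta(t_0)|\geq\frac12$ for some $t_0$, the lemma follows.

Otherwise, at all times $\lambda\in I_N$, $|V|<\frac12$ and $\sin\theta_N>\frac45$. Since $\big|1-|\sigma|\big|\leq\sqrt F$, \eqref{eqn:q1} gives
$$\tfrac45<\sin\theta_N\leq|\sigma|\sin\theta_N+\sqrt F\leq\tfrac12+C\lambda\sqrt F .$$
Thus $\lambda\sqrt F$ is bounded below by a positive constant, and so $|\sigma|\leq1+\sqrt F\leq C\lambda\sqrt F$. It follows that $|K_N|\leq C\oint\lambda\sqrt F\,|\dot\lambda|\,\dd t\leq CR_N$.
\end{proof}

\section{The proofs of the theorems}\label{sec:proof}

\subsection{Optimality in the absence of zeros}

\begin{proof}[Proof of Theorem \ref{thm:dich}(b)]
Let $\min_j\lambda_j\geq4+1/\delta$, and let $\nu$ be a point of $\Lambda$ nearest to $\lambda$. Then $|\lambda_j-\nu_j|\leq\frac\pi2|\sin\lambda_j|$ for $j\leq l$, and $\lambda_j=\nu_j$ for $j>l$. On the segment from $\lambda$ to $\nu$, the gradient of $D$ is bounded by $C\mu^{-d}$, where $\mu=\mu(\lambda)$. Therefore
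$$\delta\leq|D(\nu)|\leq|D(\lambda)|+C\mu^{-d}|\lambda-\nu|\leq C\mu^{-d}\,|h(\lambda)|.$$
So $|h|^{-1}\leq C\mu^{-d}$, and we may put $c=g\,h/|h|^2$. Then $c\cdot h=g$. Since $|g'|\leq Cg$ and $|h'|\leq C\mu^{-d}$,
$$|c|+|c'|\leq Cg\big(|h|^{-1}+|h'|\,|h|^{-2}\big)\leq C\mu^{5d+24}.$$
By Lemma \ref{lem:int} and \eqref{eqn:E}, there is $r>0$ such that $J\geq\frac34E\geq0$ for every loop with $\|x\|\leq r$.

For small $\eps$, a trajectory of either system which starts at the origin and has $|u|\leq\eps$ satisfies $|x|\leq r$ up to time $\eps$. It cannot end at a point with $x=0$ and $w<0$. Hence neither system is STLC.
\end{proof}

\subsection{The index of a loop}

\begin{proof}[Proof of Theorem \ref{thm:index}]
We use the notation of Subsection \ref{ssec:turns}. For $x\in\mathcal L(T,M,r)$ define
$$\ind(x)=\inf\{N\geq1:\ |K_N(x)|>\pi\}\in\{1,2,\dots,\infty\}.$$
If $K_N\neq0$, then $\lambda(t)\in I_N$ for some $t$. Since $\lambda\geq\|x\|^{-2}$, this proves \eqref{eqn:ind}. It remains to show that, for small $r$, the index is finite and locally constant on $\mathcal N(T,M,r)$.

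\underline{Step 1: the cost in terms of the $K_N$.} For $\lambda\geq\pi$ put
$$\gamma_N=\frac{g(\pi N)-g(\pi(N+1))}{\pi},\qquad \widehat g(\lambda)=g(\pi)-\sum_{N\geq1}\gamma_N\theta_N(\lambda),\qquad f=g-\widehat g .$$
Then $0<\gamma_N\leq CN^{-25}$. The function $f$ is smooth, vanishes at every $\pi N$, and satisfies $|f'|+|f''|\leq C\lambda^{-25}$. For $|\lambda-\pi N|\leq\pi/2$ we have
$$c(\lambda):=\frac{f(\lambda)}{\sin\lambda}=\frac{\lambda-\pi N}{\sin\lambda}\int_0^1f'\big(\pi N+\tau(\lambda-\pi N)\big)\,\dd\tau .$$
So $c$ is smooth and $|c|+|c'|\leq C\mu^{25}$, and Lemma \ref{lem:int} applies to $f$.

Let $T_N$ be the time which $\lambda$ spends in $I_N$. Since $|\sigma|\leq\lambda^3$ and $|\dot\lambda|\leq2M\lambda^{3/2}$,
\begin{equation}\label{eqn:tail}
\gamma_N|K_N|\leq\gamma_N\oint|\sigma\dot\theta_N|\,\dd t\leq CM\,N^{-20}\,T_N,\qquad\text{where }\sum_NT_N\leq T .
\end{equation}
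We may therefore integrate $\sigma\,\dd\widehat g$ term by term. For small $r$, \eqref{eqn:E} and Lemma \ref{lem:int} give
\begin{equation}\label{eqn:J}
J=E-\oint\sigma\dot f\,\dd t+\sum_N\gamma_NK_N\ \geq\ \tfrac34E-\sum_N\gamma_N|K_N| .
\end{equation}

\underline{Step 2: the terms below the index.} Write $N_*=\ind(x)$. For $N<N_*$ we have $|K_N|\leq\pi$, so $|K_N|=\dist(K_N,2\pi\Z)\leq CR_N$ by Lemma \ref{lem:quant}. Using \eqref{eqn:E} with $d=0$, we get for small $r$
$$\sum_{N<N_*}\gamma_N|K_N|\leq C\oint\lambda^{-24}\sqrt P\,\dd t\leq\frac E4 .$$
Together with \eqref{eqn:tail} and \eqref{eqn:J}, this yields
\begin{equation}\label{eqn:J2}
J\geq\tfrac12E-CMT\,N_*^{-20},
\end{equation}
where the last term is zero if $N_*=\infty$.

\underline{Step 3: local constancy.} Let $J(x)<0$. By \eqref{eqn:J2}, the index $N_*$ is finite and $E\leq CMT\,N_*^{-20}$. For $N\leq N_*$, the Cauchy--Schwarz inequality gives
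$$R_N\leq CN^9\oint\lambda^{-8}\sqrt P\,\dd t\leq CN^9\sqrt{TE}\leq\frac{CT\sqrt M}{N_*}.$$
By \eqref{eqn:ind}, $N_*$ is large when $r$ is small. So we can choose $r$, depending only on $T$ and $M$, such that Lemma \ref{lem:quant} gives $|K_N|<1$ for all $N<N_*$. We also have $|K_{N_*}|>\pi$. These finitely many strict inequalities persist for all loops near $x$, so those loops have index $N_*$ as well.

Finally, extend the function $1/\ind$ to $\mathcal N(T,M,r)\cup\{0\}$ by giving it the value $0$ at the zero loop. The extension is continuous by \eqref{eqn:ind}, takes countably many values, and vanishes only at the zero loop. It is constant on every connected set, which proves the last assertion.
\end{proof}

\subsection{Non-stabilizability}

\begin{proof}[Proof of Theorem \ref{thm:A}]
STLC and non-optimality follow from Theorem \ref{thm:dich}(a) and Subsection \ref{ssec:one}.

Suppose that a family $x_\beta$ as in the first assertion exists, with velocities bounded by $M$. Take $r$ from Theorem \ref{thm:index}. For small $\beta_1>0$, the loops $x_\beta$ with $0\leq\beta\leq\beta_1$ form a connected subset of $\mathcal N(T,M,r)\cup\{0\}$. It contains the zero loop and other loops, which is impossible.

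Suppose that the origin is locally continuously reachable in time $T$ for one of the two systems. Start from the state with $w=\beta>0$ and all other coordinates zero. The $x$-component $x_\beta$ of the resulting trajectory is a based loop with $J(x_\beta)=-\beta$. It depends continuously on $\beta$, and both $x_\beta$ and $\dot x_\beta$ tend uniformly to $0$ as $\beta\to0$. After rescaling $\beta$, this contradicts the first assertion.

Suppose now that a continuous periodic feedback stabilizes one of the two systems. In a fixed ball around the origin, the $x$-component of the right-hand side of \eqref{eqn:closed} is bounded by some $M$. Apply Lemma \ref{lem:cont} to \eqref{eqn:closed}, with $\mathbf e$ the unit vector in the direction of $w$. The lemma first gives a time $T$. Take $r$ from Theorem \ref{thm:index} for these $T$ and $M$, smaller than the radius of the ball, and let $\mathcal C$ be the corresponding connected set.

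For an element of $\mathcal C$ with parameter $\beta$, the $x$-component belongs to $\mathcal L(T,M,r)$. The $w$-component satisfies $\dot w=L_*(x,\dot x)+\beta$ and $w(0)=w(T)$, so $J(x)=-\beta T$. The $x$-components thus form a connected subset of $\mathcal N(T,M,r)\cup\{0\}$ which contains the zero loop and another loop. This contradicts Theorem \ref{thm:index}.
\end{proof}

\subsection{Undecidability}

\begin{lemma}\label{lem:upper}
For polynomial systems with integer coefficients, STLC is a $\Pi^0_2$ property.
\end{lemma}

\begin{proof}
Let $\eps>0$ be rational. Consider the following finite data:
\begin{itemize}
\item a piecewise constant control with at least $n$ pieces, rational durations, and rational values of norm at most $\eps$;
\item an invertible rational $n\times n$ matrix $A$ and a rational number $\rho>0$.
\end{itemize}
For $\tau\in\R^n$, add $\tau$ to the last $n$ durations, and let $\Phi(q,\tau)$ be the end-point of the resulting trajectory starting at $q$. Call the data an \emph{$\eps$-certificate} if, for all $|\tau|\leq\rho$, the durations are positive with sum less than $\eps$, the point $\Phi(0,\tau)$ exists, and
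\begin{equation}\label{eqn:cert}
|A\Phi(0,\tau)-\tau|<\rho .
\end{equation}
These are open conditions on a compact set of parameters. When they hold, this can be confirmed in finite time by numerical integration with rigorous error bounds. So the existence of an $\eps$-certificate is a recursively enumerable condition. It suffices to show that the system is STLC if and only if an $\eps$-certificate exists for every rational $\eps>0$.

Assume that an $\eps$-certificate exists. For $q_0,q_1$ near $0$, the map $\tau\mapsto\tau-A(\Phi(q_0,\tau)-q_1)$ sends the ball $\{|\tau|\leq\rho\}$ into itself. By Brouwer's theorem, $q_0$ can be steered to $q_1$ in time less than $\eps$. Going from $q_0$ to $0$, resting there, and going from $0$ to $q_1$, we can make the time exactly $2\eps$. If this holds for all rational $\eps$, the system is STLC.

Conversely, assume STLC. The fields $f(\cdot,u)$ with $|u|\leq\eps$ are bracket generating at $0$, and those with rational $u$ span the same vector space. Apply Krener's theorem to the negatives of the latter. We obtain fields $f_1,\dots,f_n$ and positive times with sum less than $\eps/2$ at which
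$$B(t)=e^{-t_1f_1}\circ\dots\circ e^{-t_nf_n}(0)$$
has rank $n$. We can take the times so small that $q_*=B(t)$ is reachable from $0$ in time $\eps/2$ with $|u|\leq\eps/2$.

Steer $0$ to $q_*$ and then follow $f_1,\dots,f_n$ back to $0$. Differentiating the identity $e^{t_nf_n}\circ\dots\circ e^{t_1f_1}(B(t))=0$ shows that the end-point has an invertible derivative with respect to the last $n$ durations. So \eqref{eqn:cert} holds for small $\rho$ and for $A$ close to the inverse of this derivative. Finally, approximate the first part of the control in $L^1$ by a rational piecewise constant control with $|u|\leq\eps$, and the times $t_i$ by rational numbers. The strict inequalities persist, and we obtain an $\eps$-certificate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $L_e$ be the cost function associated with the polynomial $D_e$ of Subsection \ref{ssec:dioph}. By Lemma \ref{lem:poly}, it has integer coefficients computable from $e$, it is convex in $\dot x$, and $x\equiv0$ satisfies the PMP. Its number of variables is fixed, and its degree is bounded independently of $e$. By Lemma \ref{lem:dioph} and Theorem \ref{thm:dich},
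$$W_e\text{ is infinite}\iff\Sigma'(L_e)\text{ is STLC}\iff x\equiv0\text{ is not locally optimal for }L_e .$$
So STLC is $\Pi^0_2$-hard and local optimality is $\Sigma^0_2$-hard.

STLC is $\Pi^0_2$ by Lemma \ref{lem:upper}. For local optimality, note that every based loop is a uniform limit of based polygonal loops with rational vertices and break times, whose velocities are uniformly bounded and converge almost everywhere. Hence $x\equiv0$ is locally optimal if and only if there is a rational $r>0$ such that all such polygonal loops with $\|x\|<r$ have $J\geq0$. Their costs are exactly computable rational numbers, so this is a $\Sigma^0_2$ condition.
\end{proof}

\end{document}
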